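\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{mainthm}{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newcommand{\para}{\par\smallskip\refstepcounter{subsection}(\thesubsection)\ }
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbf C}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\TT}{\mathbf T}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}

\title{The Fano threefolds through a given K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $V$ be a smooth complex Fano threefold and $S\in|-K_V|$ a smooth surface. Then $S$ is a K3 surface, and $\Pic(V)$, with the form $(D,D')\mapsto -K_V\cdot D\cdot D'$, is a primitive sublattice of $\Pic(S)$. Fix a lattice $R$ and an element $\rho\in R$ of square $2g-2$. As in \cite{B}, let $\cF_g^R$ be the stack of pairs $(V,S)$ marked by an isometry $R\to\Pic(V)$ which sends $\rho$ to $-K_V$. Let $\cK_g^R$ be the stack of K3 surfaces with a primitive embedding of $R$ in the Picard group which makes $\rho$ ample. Beauville proved that $\cK_g^R$ is irreducible and that the forgetful map $\cF_g^R\to\cK_g^R$ is smooth, of relative dimension $b_3(V)/2$. Thus a general surface of $\cK_g^R$ lies on a Fano threefold. In this note we find out exactly which surfaces do, and describe the threefolds through each of them, for all 105 families.

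Let $\cF$ be a connected component of $\cF_g^R$; this amounts to choosing a deformation family of marked Fano threefolds. Write $s:\cF\to\cK:=\cK_g^R$ for the forgetful map. The \emph{type} of a class $\delta\in\Pic(S)$ is the pair formed by $\delta^2$ and the linear form $D\mapsto\delta\cdot D$ on $R$.

\begin{mainthm}
{\rm(a)} Every non-empty fibre of $s$ is an open substack of a product of weighted projective spaces, hence is irreducible and rational. If $b_3(V)=0$, then $s$ is an open immersion.

{\rm(b)} There is a finite set of types such that $S\in\cK$ is in the image of $s$ if and only if $\Pic(S)$ contains no class of one of these types. The complement of the image is a finite union of Noether--Lefschetz divisors; in particular the image contains every $S$ with $\Pic(S)=R$.

{\rm(c)} If $\Pic(V)=\ZZ K_V$ and $g\ge4$, the image consists exactly of the Brill--Noether general surfaces, that is, those with $h^0(D)\,h^0(\rho-D)\le g$ for all classes $D\neq0,\rho$.
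\end{mainthm}

Whether $s$ is an open immersion when $b_3=0$ is asked in \cite[4.4]{B}, where a few known cases are listed and genus 12 is singled out. The smoothness of $s$ has since been extended to semi-Fano threefolds \cite{CHNP} and to Gorenstein terminal weak Fano threefolds \cite{KLPZ}. The closest global result is due to Kaloghiros, Liu, Petracci and Zhao \cite{KLPZ}: in genus 12 the forgetful map is an open immersion on K-semistable threefolds, singular ones included. Other individual families have been studied in connection with K-moduli, see for instance \cite{LZ,CKSZ}.

For $g\geq7$, part (c) is the case of ample polarizations of a statement announced by Mukai \cite{Mu}. Bayer, Kuznetsov and Macr\`i \cite{BKM} prove it for surfaces of Picard number one and list the general case as open. We deduce it from their theorem, by reversing the argument with which Greer, Li and Tian \cite{GLT} obtained the Picard group of the moduli space from Mukai's statement.

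After two preliminary sections, we treat the threefolds with $b_2=1$ in \S3 and the other primitive ones in \S4. The Theorem is proved in \S5 by induction on $b_2$; the induction forces us to allow surfaces with rational double points. Some consequences, and what remains open, are in \S6. We work over $\CC$, and weighted projective spaces are regarded as stacks.

\section{Extensions of a graded ring}

\para We consider finitely generated algebras $A=\bigoplus_{D\in R}A_D$ with $A_0=\CC$, such that $D\cdot\rho>0$ whenever $D\ne0$ and $A_D\neq0$. An \emph{extension} of $A$ is such an algebra $\tilde A$, with a non-zero divisor $t\in\tilde A_\rho$ and an isomorphism $\tilde A/(t)\cong A$. Let $T^i_k(A)$ be the part of degree $-k\rho$ of the cotangent cohomology $T^i(A,A)$. The space $\TT=\bigoplus_{k\ge1}T^1_k(A)$ is finite-dimensional; we let $\Gm$ act with weight $k$ on $T^1_k(A)$. The following is a variant of Pinkham's theory \cite{P}; see \cite{CDS} for a related description of the extensions of K3 surfaces.

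\begin{prop}\label{pinkham}
Assume that $T^0_k(A)=0$ for $k\ge1$, and that $A$ has an extension $\tilde A$ with $T^2_k(\tilde A)=0$ for $k\ge2$. Then there is a flat family of extensions $(\tilde A_b)_{b\in\TT}$ such that every extension of $A$ is isomorphic to exactly one $\tilde A_b$, by a unique isomorphism. Rescaling $t$ corresponds to the action of $\Gm$.
\end{prop}

\begin{proof}
Put $\TT'=\bigoplus_{k\ge1}T^1_k(\tilde A)$, and give degree $k\rho$ to the linear forms on $T_k^1$. The obstructions to extending, as a graded family, the tautological first order deformation of $\tilde A$ over $\TT'$ lie in the spaces $T^2_k(\tilde A)$ with $k\ge2$. So it extends to all orders. The result is algebraic, because only finitely many orders contribute to each degree. Using a lift of $t$ as one more parameter, we get a flat graded deformation of $A$ over $\TT'\times\CC$. In degree $-k\rho$ we have exact sequences
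$$A_{(1-k)\rho}\to T^1_k(A)\to T^1_k(\tilde A,A)\to0,\qquad T^1_k(\tilde A)\to T^1_k(\tilde A,A)\to T^2_{k+1}(\tilde A)=0 .$$
They show that the Kodaira--Spencer map $\TT'\times\CC\to\TT$ is onto. Restricting to a graded subspace, we get a graded deformation of $A$ over $\TT$ whose Kodaira--Spencer map is the identity. For $b=(b_k)\in\TT$, let $\tilde A_b$ be its pull-back by $t\mapsto(t^kb_k)$.

The graded liftings of a deformation of $A$ from $\CC[t]/t^k$ to $\CC[t]/t^{k+1}$ form a torsor under $T^1_k(A)$, and they have no automorphisms. Changing $b_k$ acts on this torsor by translation. Hence an extension determines successively $b_1,b_2,\dots$ and unique isomorphisms with $\tilde A_b$ modulo each power of $t$. In each degree these isomorphisms stabilize.
\end{proof}

A Fano threefold is \emph{prime} if $\Pic(V)=\ZZ K_V$. When $b_2(V)=1$ we denote by $H$ the ample generator of $\Pic(V)$.

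\begin{lem}\label{vanish}
Let $V$ be a Fano threefold with $b_2=1$, not prime of genus $12$, and $\tilde A=\bigoplus_mH^0(V,mH)$. Then $T^2_k(\tilde A)=0$ for $k\ge2$.
\end{lem}

\begin{proof}
If $V$ is a weighted complete intersection, then $T^2(\tilde A)=0$. In general $\tilde A$ is Cohen--Macaulay of dimension 4 with an isolated singularity. So $T^2_k(\tilde A)=H^2(V,\mathcal D(-k\rho))$, where $\mathcal D$ is the Atiyah extension of $T_V$ by $\cO_V$. By Serre duality it suffices to prove that $H^1(V,\Omega^1_V(m))=0$ for $m>0$.

With one exception, the remaining threefolds are complete intersections in one of the varieties
$$M=\Gr(2,5),\quad \mathrm{OGr}_+(5,10),\quad \Gr(2,6),\quad \mathrm{LGr}(3,6),\quad G_2/P_2$$
(see \cite{IP,BKM}). By the conormal sequence and the Koszul complex, we need the vanishing of groups $H^{1+j}(M,\Omega^1_M(l))$ with $0\le j\le\dim M-3$, where $l=m$ if $j=0$. For $l<0$ this is the Akizuki--Nakano theorem. For $l=0$ it holds because $h^{1,q}(M)=0$ for $q\neq1$. For $l>0$, let $\alpha$ be the simple root which defines $M$. The bundle $\Omega^1_M$ is irreducible of highest weight $-\alpha$, except for $G_2/P_2$, where it is an extension of this bundle by $\cO(-1)$. The weight $l\omega_\alpha-\alpha$ is dominant for $l\ge2$. For $l=1$ its coefficient on $\omega_\alpha$ is $-1$, so the corresponding bundle is acyclic. We conclude by Bott's theorem.

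The exception is the double cover of the quintic del Pezzo threefold $Y$ branched along a smooth $\Delta\in|2H|$. The direct image of $\Omega^1_V$ is then $\Omega^1_Y\oplus\Omega^1_Y(\log\Delta)(-1)$. The result follows from the case of $Y$ and the residue sequence, since $H^0(\cO_\Delta)\to H^1(\Omega^1_Y)$ is bijective.
\end{proof}

\section{Surfaces with double points and forbidden types}

\para\label{class} The component $\cF$ lies over a connected component $\cT$ of the stack of marked Fano threefolds. The Mori cone is constant in $\cT$ \cite{W}, and so are the types of the extremal contractions and the classes of their exceptional divisors \cite{Mo}. We use the classification and the numbering of \cite{IP,MM}. Either the members of $\cT$ are blow-ups of Fano threefolds $W$ along smooth connected curves, or they are \emph{primitive}. The primitive families are:
\begin{itemize}
\item the 17 families with $b_2=1$;
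\item seven families of $\PP^1$-bundles over $\PP^2$ or $\PP^1\times\PP^1$;
\item the six families 2-2, 2-6, 2-8, 2-18, 3-1 and 3-2, recalled in \S4.
\end{itemize}
In the blow-up case, $W$ is never prime and never belongs to 2-6 or 3-2.

\para An \emph{$R$-surface} is a K3 surface $S$ with at most rational double points, together with an embedding $R\subset\Pic(S)$ such that $\rho$ is ample and $R$ is primitive in the Picard group of the minimal resolution $\tilde S$. A \emph{class on $S$} is an element of $\Pic(\tilde S)$, and a \emph{root} is a class of square $-2$.

A \emph{threefold through $S$} is a smooth projective threefold $V$ containing $S$ as an anticanonical divisor, such that restriction identifies $(\Pic(V),-K_V)$ with $(R,\rho)$. Let $\cF_S$ be the groupoid of the threefolds through $S$ which belong to $\cT$; its isomorphisms are the identity on $S$. We say that $S$ \emph{occurs} if $\cF_S$ is not empty. A type is \emph{forbidden} if no surface which occurs carries a class of this type, and $S$ is \emph{admissible} if it has no class of a forbidden type. We will prove:
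\begin{itemize}
\item[(A)] \emph{If $S$ occurs, there is a family of objects of $\cF_S$, over an open substack $\Pi_S$ of a product of weighted projective spaces, which induces an equivalence $\Pi_S(\CC)\to\cF_S$.}
\item[(B)] \emph{Every admissible surface occurs.}
\end{itemize}
For the prime families, and for 2-6 and 3-2, we prove (A) and (B) only for smooth $S$. By (\ref{class}) this suffices for the induction.

\begin{lem}\label{sd}
Let $S$ be admissible and $D\in R$. If $D$ is nef, or base point free, on all the surfaces which occur, then so it is on $S$. If $D$ is primitive, $D^2\ge4$, and $|D|$ defines a birational morphism on all the surfaces which occur, then so it does on $S$.
\end{lem}

\begin{proof}
We may assume $D^2\ge0$ and $D\cdot\rho>0$. Then $D$ is nef if and only if there is no root with $\delta\cdot\rho>0>\delta\cdot D$. By \cite{SD}, a nef $D$ has base points if and only if $D^2>0$ and there is a class with $F^2=0$, $F\cdot D=1$. A primitive base point free $D$ with $D^2\ge4$ fails to be birational if and only if there is a class with $F^2=0$, $F\cdot D=2$. These are all conditions on types.
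\end{proof}

\begin{lem}\label{cond}
Let $S$ be a K3 surface with rational double points. A finite birational morphism $\psi$ from $S$ onto an integral Gorenstein surface with trivial dualizing sheaf is an isomorphism.
\end{lem}

\begin{proof}
By duality for $\psi$, the conductor is an ideal of $\cO_S$ isomorphic to $\cO_S$. So it is the unit ideal.
\end{proof}

\begin{lem}\label{minus}
Let $\nu:S\to\bar S$ be a birational morphism of K3 surfaces with rational double points, and $\xi$ a $\nu$-ample line bundle. Then $R^1\nu_*\xi^{-1}=0$ if and only if $\xi\cdot\delta\le1$ for every root $\delta$ supported on the curves contracted by $\tilde S\to\bar S$. In that case $\nu_*\xi$ is reflexive with dual $\nu_*\xi^{-1}$, it generates $\xi$, and $S$ is the blow-up of any ideal of $\cO_{\bar S}$ isomorphic to $\nu_*\xi$.
\end{lem}

\begin{proof}
The direct images can be computed on $\tilde S$. If an effective contracted root has $\xi\cdot\delta\ge2$, then $\chi(\xi^{-1}|_\delta)<0$, so $R^1\nu_*\xi^{-1}\ne0$.

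For the converse we use \cite{A,Li}: the sheaf $\nu_*\xi$ generates $\xi$, we have $R^1\nu_*\xi=0$, and the maps $(\nu_*\xi)^{\otimes k}\to\nu_*(\xi^k)$ are onto. Moreover the maximal ideal of a singular point of $\bar S$ generates $\cO_{\tilde S}(-Z)$, where $Z$ is the highest root over that point. Hence a curve $\Gamma\subset\tilde S$ without contracted components embeds in $\bar S$ as soon as $\Gamma\cdot Z\le1$ for all these $Z$. Locally on $\bar S$, take for $\Gamma$ the divisor of a general section of $\xi$. Then $\cO_{\bar S}\to\nu_*\cO_\Gamma$ is onto, so $R^1\nu_*\xi^{-1}=0$. The statement on duals now follows from Grothendieck duality, and the last one from $S=\operatorname{Proj}\bigoplus_k\nu_*(\xi^k)$.
\end{proof}

\begin{lem}\label{semi}
{\rm(i)} A threefold through an $R$-surface has arbitrarily small deformations which are threefolds through smooth surfaces that occur.

{\rm(ii)} In a smooth connected family of threefolds through $R$-surfaces, if one member belongs to $\cT$, then all do.
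\end{lem}

\begin{proof}
Let $V$ be a threefold through $S$. Then $-K_V$ is nef and big, and the curves on which it has degree zero are disjoint from $S$. They cannot fill a divisor, since $\Pic(V)$ injects in $\Pic(S)$. So they are finitely many rational curves, and $V$ is semi-Fano. By \cite[Theorems 4.7 and 6.8]{CHNP}, a general $S'\in|-K_V|$ is smooth, and the deformations of $(V,S')$ map smoothly onto those of $(S',R)$. As the image of $s$ is dense in $\cK$, this gives (i).

To be Fano is an open condition. Suppose that a member contains a rational curve with $K_V\cdot\Gamma=0$, and let $d$ be the dimension of the base. The space of maps from $\PP^1$ to the fibres has dimension at least $3+d$ at the normalization of $\Gamma$. Its fibre there has dimension 3, because $\Gamma$ is isolated. So $\Gamma$ deforms to all nearby members, and not to be Fano is also an open condition. This gives (ii).
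\end{proof}

\begin{prop}\label{cox}
Suppose that there is a set $\Sigma\subset R$ with the following properties for every $V$ in $\cT$: the Cox ring $\tilde A=\bigoplus_DH^0(V,D)$ is generated in the degrees $\Sigma$; $H^1(V,D-\rho)=0$ for $D\in\Sigma$; and $T^2_k(\tilde A)=0$ for $k\ge2$. Then {\rm(A)} holds, with $\Pi_S$ open in one weighted projective space.
\end{prop}

\begin{proof}
Fix line bundles on $S$ representing a basis of $R$, and extend them to $V\in\cF_S$. The kernel of $\tilde A\to\bigoplus_DH^0(S,D)$ is generated by an equation $t$ of $S$. The image $A$ is the subring generated by the $H^0(S,D)$, $D\in\Sigma$, so it does not depend on $V$. Thus $\cF_S$ is a full subgroupoid of the groupoid of extensions of $A$ up to rescaling of $t$.

The variety $\Spec A$ contains as a dense open subset a torsor over $S$ under the torus $\mathrm{Hom}(R,\Gm)$. So a derivation of degree $-k\rho$ gives, on the smooth locus of $S$, a section of an extension of $T_S(-k\rho)$ by copies of $\cO_S(-k\rho)$. For $k\geq1$ there are none, and Proposition \ref{pinkham} applies.

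It remains to see that the set of $b\in\TT$ coming from $\cF_S$ is open. Let $V_b$ be the GIT quotient of $\Spec\tilde A_b$ by the torus, with respect to $\rho$. These form a projective family containing $S$. If $b$ comes from $V$, the semistable locus is smooth and is a torsor over $V_b=V$. These conditions are open, so $V_{b'}\in\cF_S$ for $b'$ near $b$. The map from $\tilde A_{b'}$ to the Cox ring of $V_{b'}$ is a map of extensions of $A$, hence an isomorphism. Finally $V_0$ is a cone over $S$, so $b\ne0$.
\end{proof}

\section{Threefolds with $b_2=1$}

Here $R=\ZZ H$, and we write the type of $\delta$ as $(\delta^2,\delta\cdot H)$. The notation $(0,\le d)$ stands for the types $(0,1),\dots,(0,d)$. Line bundles on $V$ have no $H^1$, so (A) follows from Lemma \ref{vanish} and Proposition \ref{cox}, except in genus 12, for which see (\ref{twelve}). Property (B) is contained in the following statement, where $V_d$ is the del Pezzo threefold of degree $d$.

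\begin{prop}\label{table}
The types listed below are forbidden. An $R$-surface without classes of these types occurs, provided it is smooth when $V$ is prime.
$$\begin{array}{l|l||l|l}
V&\text{types}&V\text{ prime}&\text{types}\\ \hline
\PP^3&(0,\le2)&g=2&\text{none}\\
\text{quadric}&(0,\le3)&g=3&(0,1)\\
V_1&\text{none}&g=4&(0,\le2)\\
V_2&(0,1)&g=5&(0,\le3)\\
V_3&(0,\le2)&g=6&(0,\le3),(2,5)\\
V_4&(0,\le3)&g=7&(0,\le4),(2,5),(2,6)\\
V_5&(0,\le4),(2,5)&g=8&(0,\le4),(2,6),(2,7)\\
&&g=9&(0,\le5),(2,6),(2,7)\\
&&g=10&(0,\le5),(2,7),(2,8),(4,9)\\
&&g=12&(0,\le6),(2,7),(2,8),(2,9),(4,10),(4,11)
\end{array}$$
\end{prop}

The proof takes up (\ref{ci}) to (\ref{high}).

\para\label{ci} Let $H^2\le8$ on $S$. By \cite{Ma,SD}, for $H^2\geq4$ the class $H$ is base point free if and only if there is no class of type $(0,1)$, and very ample if and only if there is none of type $(0,\le2)$. For $H^2=8$, the surface is cut out by quadrics if and only if there is none of type $(0,\le3)$. For $H^2=6$ and $H$ very ample, a class of type $(0,3)$ gives a plane cubic in $S$, hence a plane in the quadric containing $S$. Conversely, if this quadric is singular, its planes cut out a pencil of type $(0,3)$. This shows that the listed types are forbidden, and settles the cases of $\PP^3$ and of the quadric.

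In the other cases, a surface without the listed types is a complete intersection $f_1=\dots=f_c=0$ (\emph{loc.\ cit.}), with $\deg f_1=2$, of one of the following kinds:
$$(2,6)\subset\PP(1^3,2,3),\quad(2,4)\subset\PP(1^4,2),\quad(2,3)\subset\PP^4,\quad(2,2,2)\subset\PP^5.$$
When $H^2=2$ and $|H|$ has a base point, this is the Weierstrass model. The surface avoids the singular points of the ambient space, since $H$ is Cartier.

For index 2, let $V$ be defined by $f_j+g_jf_1=0$ $(j\ge2)$, with $g_j$ general. It is smooth outside $S$ by Bertini's theorem, and at the smooth points of $S$ because $S$ is a Cartier divisor in it. It is also smooth at the double points, where the $df_j$ have rank $c-1$. For index 1 and $S$ smooth, add a variable $t$ of degree 1 and take the equations $f_j+tg_j=0$ $(j\geq1)$, with $g_j$ general.

\para Let $H^2=10$. A surface which occurs is cut out by quadrics. So its smooth hyperplane sections carry no $g^1_3$ and no $g^2_5$, and the types $(0,\le3)$ and $(2,5)$ are forbidden.

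Conversely, let $S$ have no class of these types. By \cite{SD} it embeds in $\PP^6$ and is cut out by six quadrics. By \cite[Theorem 2.3]{DK}, it is then a quadric section of a threefold $Y$, the intersection of $\PP^6$ with a cone over $\Gr(2,5)$. (The simplicity condition (d) of that theorem follows from the others by restriction to a smooth hyperplane section, as in the proof given there.) The surface avoids the vertex, where its embedding dimension would be at least 5. So we can take the vertex to be a point, and $S$ is the intersection of the cone with four hyperplanes and a quadric. If $S$ is smooth, a general intersection of three hyperplanes and a quadric through $S$ is a smooth prime threefold of genus 6.

We turn to $V_5$; compare \cite[\S2]{GLT}. Let $\cU^*$ be the pull-back to $\tilde S$ of the dual tautological bundle. It is globally generated, with $c_1=H$ and $c_2=4$. The space $\CC^5$ of its tautological sections injects in $H^0(\cU^*)$, since otherwise $Y$ would contain $\Gr(2,4)$. The kernel $N$ of $\Lambda^2\CC^5\to H^0(S,H)$ has dimension 3 or 4. The threefold $Y$ is a smooth $V_5$ exactly when $N$ contains no non-zero decomposable element; note that it contains one if $\dim N=4$.

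Suppose that it does. Two independent sections of $\cU^*$ then span a subsheaf of rank one, which gives
$$0\to\cO(F)\to\cU^*\to I_Z(M)\to0,\qquad h^0(F)\ge2,\quad F+M=H,\quad F\cdot M\le4.$$
The class $M$ is nef, and it is non-zero because $c_2\ne0$. We apply the Hodge index theorem. If $M\cdot H\ge6$, the moving part of $F$ has type $(0,\le4)$. If $M\cdot H\le5$, either $M$ has type $(2,5)$, or $M^2=0$ and $M\cdot H=F\cdot M\le4$. So a surface without the listed types lies on $V_5$.

Finally, let $S\subset V_5$ carry a class $F$ of type $(0,4)$. Then $\chi(\cU^*(-F))=1$, so $\cO(F)$ or $\cO(H-F)$ maps non-trivially to $\cU^*$. Both have at least two sections. Since $H^1(V_5,\cU^*(-2))=0$, we have $H^0(\tilde S,\cU^*)=\CC^5$. We obtain a decomposable element of $N$, a contradiction.

\para\label{bn} Let $V$ be prime with $g\ge4$, and let $S\subset V$ occur. A very general $S'\in|-K_V|$ has Picard group $\ZZ H$ by the Noether--Lefschetz theorem, and $C=S\cap S'$ is smooth. By \cite{La}, every line bundle on $C$ satisfies $h^0h^1\le g$. If $D$ and $H-D$ are classes on $S$ of positive degree, their sections restrict injectively to $C$. Hence $h^0(D)h^0(H-D)\le g$.

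In particular a smooth $S$ which occurs is Brill--Noether general. Each type $(n,d)$ listed for $g\geq4$ satisfies $(\frac n2+2)(\frac n2+g+1-d)>g$, so by Riemann--Roch it violates the above inequality. These types are therefore forbidden, and they are absent from Brill--Noether general surfaces. Thus part (c) of the Theorem will follow from Proposition \ref{table}.

\para\label{high} Let $g\ge7$. We use two known results.

The first is \cite[Theorems 1.1 and 1.3]{BKM}. For $g\le10$, the prime threefolds are the smooth transverse linear sections of a homogeneous variety $M_g$, one of the last four in the proof of Lemma \ref{vanish}; put $G=\mathrm{Aut}(M_g)$. For $g=12$, they are the smooth threefolds in $\Gr(3,7)$ formed by the subspaces isotropic for a net of skew forms; put $G=\mathrm{PGL}_7$. For a K3 surface of Picard number one, the presentation as a linear section of $M_g$, or as a hyperplane section of such a threefold in $\Gr(3,7)$, is unique up to $G$.

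The second concerns the coarse moduli space $\mathsf K$ of quasi-polarized K3 surfaces of genus $g$. By \cite{BLMM} and Bruinier's formula \cite{Br}, its Picard group has rank $7,7,8,9,11$ for $g=7,8,9,10,12$. This space is normal and $\mathbf Q$-factorial, and its regular functions are constant.

Let $O$ be the variety of all such presentations of smooth surfaces, and $\pi:O\to\mathsf K$ the moduli map. By Bertini's theorem its image is the open set $U$ of smooth surfaces which occur. Let $n$ be the number of divisorial components of $\mathsf K\smallsetminus U$, and $e$ the rank of $\cO(O)^*/\CC^*$. Since $\cO(U)^*$ injects in $\cO(O)^*$, we have
$$n\le\operatorname{rk}\Pic(\mathsf K)+e.$$
Each listed type, and also the type $(-2,0)$, gives a component of $\mathsf K\smallsetminus U$, on which the generic Picard lattice is spanned by $H$ and a class of that type. These components are distinct, and their number is $7,7,8,9,12$ respectively.

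For $g\le10$, the variety $O$ is the complement in a Grassmannian of the locus of non-transverse sections, which is irreducible. This locus is a hypersurface, because a pencil of anticanonical surfaces on $V$ always has singular members, as one sees from Euler characteristics. So $O$ is affine, $e=0$, and there are no other divisorial components.

For $g=12$, let $O_1$ be the variety of nets $N$ which define a transverse section of $N^*\otimes\Lambda^2\cU^*$ on $\Gr(3,7)$. Transversality fails at a zero $P\subset\CC^7$ when some non-zero $\lambda\in N\otimes\Lambda^2P$ has zero contraction in $P\otimes(\CC^7/P)^*$. For fixed $P$ and $\lambda$, this imposes on a basis of $N$ eight independent linear conditions if $\lambda$ has rank one, and twelve otherwise. Hence the complement of $O_1$ in the Grassmannian of nets is a union of two irreducible sets. Now $O$ is the complement, in a $\PP^{13}$-bundle over $O_1$, of a divisor which meets each fibre in an irreducible hypersurface. So $O$ is affine over $O_1$ and has the same units. It follows that $e\le1$, with equality only if both irreducible sets are hypersurfaces. But $12\le n\le11+e$. So $n=12$, $e=1$, and $O_1$ and $O$ are affine.

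In all cases, let $U'\supset U$ be the complement in $\mathsf K$ of the divisors above; then $U'\smallsetminus U$ has codimension at least two. A very general fibre of $\pi$ is one orbit, so an invariant function on $O$ descends to a rational function on $U$. This function is regular because $O\to U$ is onto, and it extends to $U'$ by normality. We get a morphism $\sigma:U'\to O/\!\!/G$ to the affine quotient. On the other hand $\pi$ factors through a morphism $O/\!\!/G\to U$. Its composition with $\sigma$ is the identity on $U$, hence on $U'$. Therefore $U'=U$, which proves Proposition \ref{table}. \qed

\para\label{twelve} It remains to prove (A) in genus 12. First, in any family with $b_3=0$, \emph{the objects of $\cF_S$ have no automorphisms} when $S$ is smooth. Indeed their automorphism groups are finite, since $H^0(T_V(-S))=H^0(\Omega^2_V)=0$. A non-trivial automorphism would fix $S$ and finitely many other points, and would act trivially on $H^2(V)$. The Lefschetz formula would give $24\le2+2b_2(V)$, whereas $b_2(V)\le10$.

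Next, $s$ is separated. Let $\mathcal V,\mathcal V'$ be two families of threefolds of $\cT$ over a smooth pointed curve, through the same family $\mathcal S$ of smooth surfaces. Suppose they are isomorphic away from the central fibres $V_0,V_0'$, by a map which is the identity on $\mathcal S$. This map respects the top forms with logarithmic poles along $\mathcal S+V_0$ and $\mathcal S+V_0'$, normalized by their residue on $\mathcal S$. So $V_0'$ is a log canonical place of $(\mathcal V,\mathcal S+V_0)$. The places over the marked point other than $V_0$ are ruled over the K3 surface $S_0$, whereas $V_0'$ is rationally connected. Hence the map is an isomorphism in codimension one, and so an isomorphism because $-K$ is relatively ample.

In genus 12 the map $s$ is thus \'etale, representable and separated. Its very general fibre is one point by \cite{BKM}. So every fibre has at most one point; compare \cite{KLPZ}.

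\section{The other primitive threefolds}

\para\label{bundles} \emph{$\PP^1$-bundles.} Let $B=\PP^2$ or $\PP^1\times\PP^1$, and $R=\Pic(B)\oplus\ZZ\xi$, where $\xi$ has degree one on the fibres. Let $f:V\to B$ be any $\PP^1$-bundle through $S$ with this marking. The map $\pi=f|_S$ has degree 2. It is given by the complete linear systems of the generators of the nef cone of $B$, so it depends only on $S$. Since $Rf_*\cO_V(\xi-\rho)=0$, we have $V=\PP(\pi_*\xi)$. This proves (A), with $\Pi_S$ a point. Moreover $R^1f_*\cO_V(-\xi)=0$ implies $R^1\pi_*\xi^{-1}=0$. By Lemma \ref{minus}, applied to the Stein factorization of $\pi$, the roots orthogonal to $\Pic(B)$ with $\xi\cdot\delta\ge2$ have forbidden types.

Let $S$ be admissible. Lemma \ref{sd} gives $\pi:S\to B$. By Lemma \ref{minus} the sheaf $\pi_*\xi$ is reflexive, hence locally free of rank 2, and it generates $\xi$. We get a map $\psi:S\to V:=\PP(\pi_*\xi)$, birational onto its image. The classes $\det\pi_*\xi$ and $\psi_*[S]$ are determined by intersection numbers in $R$, so they are the same as for a surface which occurs. Thus $\psi^*(-K_V)=\rho$, the map $\psi$ is finite, and its image is anticanonical. By Lemma \ref{cond}, $V$ is a threefold through $S$. A deformation as in Lemma \ref{semi}(i) is still a $\PP^1$-bundle over $B$, so it belongs to $\cT$ by the uniqueness just proved. By Lemma \ref{semi}(ii), so does $V$. This proves (B).

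\para \emph{Double covers.} In the following families $V$ is a double cover of a toric threefold $Y$, branched along a smooth member of $|2L|$, and $\rho=-K_Y-L$:
\begin{itemize}
\item 2-2: $Y=\PP^1\times\PP^2$, $L=(1,2)$, $\rho=(1,1)$;
\item 2-18: $Y=\PP^1\times\PP^2$, $L=(1,1)$, $\rho=(1,2)$;
\item 2-8 and 3-1: $Y$ is the blow-up of $\PP^3$ at a point, resp.\ $(\PP^1)^3$, and $L=\rho$.
\end{itemize}
Let $X$ be the total space of $L$ and $w$ its fibre coordinate. By a polynomial we mean an element of $\mathrm{Cox}(Y)[w]$. The Cox ring of $V$ is the quotient of this polynomial ring by one equation of degree $2L$, monic in $w$, so its $T^2$ vanishes. The degree $D$ of a generator is either nef and big, or the class of an integral surface with $H^1(\cO)=0$. In both cases $H^1(V,D-\rho)=H^2(V,-D)^*=0$. So (A) follows from Proposition \ref{cox}.

Let $S$ be admissible. By Lemma \ref{sd}, the generators of the nef cone of $Y$ define a morphism $\phi:S\to Y$. (For 2-8 we get maps to $\PP^2$ and $\PP^3$, given by classes $H_1$ and $H_2$. The root $H_2-H_1$ is effective, so the first map is a linear projection of the second.) The morphism $\phi$ is finite and $\phi_*[S]=2\rho$. Hence $\phi(S)$ has class $2\rho$ and $\deg\phi=1$, or class $\rho$ and $\deg\phi=2$.

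Since $L$ is very ample on $V$, it is birational on $S$. So for $w$ general in $H^0(S,L)$ the map $\psi=(\phi,w):S\to X$ is birational onto its image. On a surface which occurs, all sections of $\rho$ and of $2L$ are given by polynomials, and $h^0$ of these ample classes is the same as on $S$. Hence $S$ satisfies a relation $u$ of degree $\rho$, and a relation $v$ of degree $2L$ which is not a multiple of $u$.

We claim that $u$ is irreducible and that $v$ may be taken monic in $w$. If $\deg\phi=2$, then $w$ is not defined on $\phi(S)$. So $u$ is the equation of $\phi(S)$, and it divides every relation of the form $aw+b$. If $\deg\phi=1$, then $u=yw+c$ with $y\ne0$ of degree $\rho-L$. When $L=\rho$ we can add to $v$ a multiple of $wu$. Otherwise we are in the case 2-18. There $h^0(S,L)=7>h^0(Y,L)$, so $w$ does not come from $Y$, and the linear form $y$ does not divide $c$. If $v=aw+b$, the form $ac-by$ has degree $(2,3)$ and vanishes on $\phi(S)$, which has class $(2,4)$. It is therefore zero, and $u$ divides $v$, a contradiction. This proves the claim.

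The surface $u=v=0$ is thus finite over $Y$, with direct image $2\rho$. So it is equal to $\psi(S)$, and it is isomorphic to $S$ by Lemma \ref{cond}. The system $|2L-\rho|$ on $Y$ has no base point. For a general section $h$ of it, the threefold $v+hu=0$ is smooth, as in (\ref{ci}). It belongs to $\cT$ and passes through $S$, which proves (B).

\para \emph{The family 2-6.} Now $Y=\PP^2\times\PP^2$ and $L=\rho=(1,1)$. The threefolds are defined in $X$ by one equation of degree $\rho$ and a monic one of degree $2\rho$. Property (A) follows as before.

For $S$ smooth and admissible we obtain $\phi$ and $\psi$ as before, with $\deg\phi\le2$. We also obtain two independent relations $u_1,u_2$ of degree $\rho$, and a relation $v$ of degree $2\rho$ outside their ideal. A form of degree $(1,1)$ on $Y$ which vanishes on $S$ is irreducible. So if some $u_i$ involves $w$, the equations $u_1=u_2=0$ define an integral threefold; we can then make $v$ monic by adding a multiple of $wu_i$. If no $u_i$ involves $w$, then $\phi(S)$ lies in the surface $u_1=u_2=0$ of degree 6 in $Y$. Since $\rho^2=12$, it equals this surface and $\deg\phi=2$; so $v$ is monic as before.

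In both cases the three equations define a surface of degree 12, which is $S$ by Lemma \ref{cond}. General equations of degrees $\rho$ and $2\rho$ through $S$ define a smooth threefold, by Bertini's theorem.

\para \emph{The family 3-2.} Let $X$ be the $\PP^2$-bundle over $\PP^1\times\PP^1$ with coordinates $x_0,x_1$ of degree $F_1$, $y_0,y_1$ of degree $F_2$, $e$ of degree $E$, and $z_0,z_1$ of degree $H=E+F_1+F_2$. The threefolds are the smooth members of $|2H+F_2|$ whose intersection with $e=0$ is irreducible. This intersection is then isomorphic to $\PP^1\times\PP^1$. We have $\rho=H+F_1$, and in $R$ we have $E^2=-2$, $E\cdot\rho=2$ and $H^2=8$.

As above $H^1(V,D-\rho)=0$ for $D=F_1,F_2,E,H$, and the sections of these four classes on $X$, on $V$ and on $S$ are the same. So the embedding $S\subset X$ is determined by $S$ up to an automorphism of $X$, and isomorphisms in $\cF_S$ respect the embeddings in $X$. Thus $\cF_S$ is an open subset of the system of members of $|2H+F_2|$ which contain $S$. This proves (A).

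Let $S$ be smooth and admissible. By Lemma \ref{sd}, the classes $F_1,F_2,H$ have no base point and $H$ is birational. The root $E$ has a section $e$. Complete the sections $ex_iy_j$ to a basis of $H^0(S,H)$ by $z_0,z_1$. We get a finite map $\psi:S\to X$, birational onto its image.

There is a relation $u$ of degree $\rho$, since the spaces of sections on $X$ and $S$ have dimensions 10 and 9. It is irreducible, because $e$, the forms on $\PP^1\times\PP^1$ and the forms of degree $H$ do not vanish on $S$. In degree $2H+F_2$ the dimensions are 30 and 26, and the multiples of $u$ are the $ue\,b(y)$ with $b$ quadratic. So there is a relation $v$ which is not a multiple of $u$. The surface $u=v=0$ has the class of $\psi_*[S]$, hence is $S$ by Lemma \ref{cond}.

The divisor $e=0$ is $\PP^1_x\times\PP^1_y\times\PP^1_z$. On it $\rho=(1,0,1)$, and $v$ is a form $q(y,z)$ of bidegree $(1,2)$. If $q$ were zero or reducible, it would vanish on some $\PP^1_y\times\{z\}$. Then $S$ would contain a curve $\{x\}\times\PP^1_y\times\{z\}$, on which $\rho$ has degree zero. So $q=0$ is a smooth irreducible curve. For $b$ general, the threefold $v+ue\,b(y)=0$ is smooth along its smooth Cartier divisors $u=0$ and $e=0$, and elsewhere by Bertini's theorem. This proves (B).

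\section{Proof of the theorem}

\para\label{down} Suppose that the members of $\cT$ are blow-ups $f:V\to W$ of smooth connected curves $C$ of genus $\gamma$, and that (A) and (B) hold for the family $\cT_W$ of $W$. We have $R=R_W\oplus\ZZ E$ and $\rho=\rho_W-E$, with $E^2=2\gamma-2$ and $E\cdot\rho_W>0$.

Let $V$ be any such blow-up, Fano or not, which is a threefold through $S$. Let $\nu:S\to\bar S$ be the contraction defined by $\rho_W$. The surface $f(S)$ is anticanonical in $W$ and contains $C$, and by Lemma \ref{cond} it is isomorphic to $\bar S$. So $\bar S$ occurs for $\cT_W$. Since $R^1f_*\cO_V(E)=0$, we also have $R^1\nu_*\cO_S(E)=0$. Using Lemma \ref{minus} with $\xi=\cO_S(-E)$, we see that the following classes have forbidden types:
\begin{itemize}
\item the roots orthogonal to $\rho_W$ but not to $R_W$;
\item the roots orthogonal to $\rho_W$ with $|\delta\cdot E|\ge2$;
\item the classes whose type with respect to $R_W$ is forbidden for $\cT_W$.
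\end{itemize}

Now let $S$ be any admissible surface. By Lemma \ref{sd} the class $\rho_W$ is nef, so it defines $\nu:S\to\bar S$. By the list above, $\bar S$ is an admissible $R_W$-surface, hence it occurs. By Lemma \ref{minus}, the projective space $|E|$ on $S$ parametrizes the curves $C\subset\bar S$ whose ideal is isomorphic to $\nu_*\cO_S(-E)$, and $S$ is the blow-up of $\bar S$ along each of them. Let $P_S\subset|E|$ be the open set of smooth connected curves.

For $(W,C)$ in $\Pi_{\bar S}\times P_S$, the blow-up of $W$ along $C$ is a threefold through $S$. By the preceding paragraph, every blow-up of the given kind through $S$ arises in this way. Isomorphisms of these blow-ups over $S$ correspond to isomorphisms of the pairs $(W,C)$ over $\bar S$.

\begin{lem}\label{curve}
If $S$ is admissible, then $P_S$ is not empty.
\end{lem}

\begin{proof}
The group generated by the reflections in the roots orthogonal to $\rho_W$ fixes $R_W$. Let $E_0$ be the element of the orbit of $E$ which is non-negative on the curves contracted by $\tilde S\to\bar S$. It has degree at most 1 on the highest root over each singular point. So a smooth connected member of $|E_0|$ maps isomorphically onto a curve of $P_S$. Conversely, the strict transform of a curve of $P_S$ has the same two properties as $E_0$, and it is congruent to $E_0$ modulo the contracted curves. Its class is therefore $E_0$, since each coset of a root lattice in the weight lattice contains only one dominant weight which is minuscule or zero.

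The class $E_0$ is primitive and effective. We claim that $|E_0|$ has no smooth connected member if and only if there is a class $\delta$ of one of the following kinds:
\begin{itemize}
\item $\gamma\ge1$, $\delta^2=-2$, $\delta\cdot\rho_W>0$ and $\delta\cdot E_0<0$;
\item $\gamma\ge2$, $\delta^2=0$ and $\delta\cdot E_0=1$;
\item $\gamma=0$, $\delta^2=-2$, $0<\delta\cdot\rho_W<E\cdot\rho_W$ and $\delta\cdot E_0<0$.
\end{itemize}
For $\gamma\ge1$ this follows from \cite{SD}. Let $\gamma=0$. If $E_0$ is an irreducible curve, an effective $\delta$ with $\delta\cdot E_0<0$ contains it, so $\delta\cdot\rho_W\ge E\cdot\rho_W$. If it is not, take a component $\delta$ of $E_0$ with $\delta\cdot E_0<0$; this is a root and $\delta\cdot\rho_W>0$. If we had $\delta\cdot\rho_W=E\cdot\rho_W$, then $Z=E_0-\delta$ would be contracted and would satisfy $Z^2=2E_0\cdot Z\ge0$. This would force $Z=0$, so the claim holds.

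Using the reflections we can replace $E_0$ by $E$ in these conditions. They become conditions on types. These types are forbidden, because $P_S\ne\emptyset$ for the surfaces which occur.
\end{proof}

\para If $S$ occurs, the connected family of blow-ups over $\Pi_{\bar S}\times P_S$ contains a member of $\cT$. By Lemma \ref{semi}(ii) all its members belong to $\cT$. So (A) holds with
$$\Pi_S=\Pi_{\bar S}\times P_S .$$
If $S$ is admissible, Lemma \ref{curve} gives a blow-up $V$ through $S$. Deform it as in Lemma \ref{semi}(i) to a threefold $V'$ through a surface $S'$ which occurs. A small deformation of $V$ is still the blow-up of a member of $\cT_W$ along a smooth curve \cite{Mo}. So $V'$ lies in the family over $\Pi_{S'}$ by (\ref{down}), and it belongs to $\cT$. By Lemma \ref{semi}(ii) so does $V$, which proves (B).

\para By \S3, \S4 and induction on $b_2$, properties (A) and (B) hold for smooth surfaces in all families. The family over $\Pi_S$ defines a morphism from $\Pi_S$ to the fibre of $s$ at $S$. Both are smooth Deligne--Mumford stacks, and the morphism is an equivalence on complex points, so it is an isomorphism. If $b_3=0$, the map $s$ is \'etale. Its non-empty fibres are single points, without automorphisms by (\ref{twelve}), so it is an open immersion. This proves (a).

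By (B), the complement of the image is the union, over the forbidden types, of the loci of surfaces having a class of that type. Such a class does not lie in $R$. So each of these closed loci is empty or of pure codimension one, by \cite[Proposition 1.4]{B}. There are countably many of them, and their union is closed because $s$ is open. Hence finitely many suffice, which proves (b). Part (c) follows from Proposition \ref{table} and (\ref{bn}). \qed

\section{Consequences and comments}

\begin{cor}
Whether a polarized K3 surface $(S,h)$ is an anticanonical divisor of a Fano threefold, with $h=-K|_S$, depends only on the pair $(\Pic(S),h)$. It is one as soon as this pair is isomorphic to $(\Pic(V),-K_V)$ for some Fano threefold $V$. \qed
\end{cor}

The second assertion removes the genericity assumption from the existence part of \cite[Corollary 4.1]{B}.

\begin{cor}
Let $V,V'$ be Fano threefolds with $b_3=0$ in the same marked family, and $S,S'$ smooth anticanonical divisors. Every isomorphism $S\to S'$ compatible with the markings extends uniquely to an isomorphism $V\to V'$. \qed
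\end{cor}

\begin{cor}
A smooth Brill--Noether general K3 surface with a primitive ample polarization of genus $7,8,9$ or $10$ is a transverse linear section of $M_g$. In genus $12$ it is a hyperplane section of a unique smooth prime Fano threefold. \qed
\end{cor}

\para The proof computes the fibres. For instance, if $S$ is a smooth quartic surface and $\cT$ is the prime family of genus 3, then $\TT$ is the part of degree at most 3 of the Jacobian ring of $S$. The fibre is therefore open in $\PP(1^{16},2^{10},3^4,4)$. Each blow-up of a curve $C$ multiplies the fibre by an open subset of $|C|$.

\para We have treated the components of $\cF_g^R$ one at a time, and have not determined their number. It is one when $b_2=1$. In general one would have to decide whether $(R,\rho)$ determines the family, and whether monodromy realizes every isometry of $R$ fixing $\rho$. For $b_2\ge2$ a sufficient set of forbidden types can be read off from Lemma \ref{sd}, \S4 and \S5, but we have not tabulated it. Finally, (\ref{high}) says nothing about Mukai's statement for polarizations which are only nef.

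\end{document}
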